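\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb R}
\newcommand{\hZ}{h\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\tO}{\widetilde O}
\newcommand{\tS}{\widetilde O_{\mathcal S}}
\newcommand{\hp}{\widehat\varphi}
\newcommand{\ul}{\underline}

\title[Inflation of the Sobolev norms of DNLS]{Inflation of the discrete Sobolev norms for the focusing cubic discrete nonlinear Schr\"odinger equation on $h\mathbb Z$}
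\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the focusing cubic discrete nonlinear Schr\"odinger equation on a grid of mesh $h$, mass and energy bound the $L^2$ and $H^1$ norms uniformly in time and in $h$. We prove that no other $H^s$ norm with $s>-1/2$ has such a bound, although all of them do for the continuous equation. The proof follows a soliton while the lattice slows it down from any given speed to any smaller positive speed. All the kinetic energy that it loses is transferred to frequencies of order $h^{-1/2}$.
\end{abstract}

\maketitle

\section{Introduction}

The focusing cubic discrete nonlinear Schr\"odinger equation (DNLS) on the grid $\hZ$ is
\begin{equation}\label{dnls}
i\partial_tu+\Delta_hu+|u|^2u=0,\qquad \Delta_hu(x)=\frac{u(x+h)-2u(x)+u(x-h)}{h^2}.
\end{equation}
Complex conjugation gives the sign convention of \cite{B,BF}. The flow is global in $L^2(\hZ)$, where $\|u\|^2=h\sum|u(x)|^2$. For real $s$ we set
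\[
\|u\|_{H^s(\hZ)}=\|(1-\Delta_h)^{s/2}u\|,\qquad \|u\|_{\dot H^1(\hZ)}=\|(-\Delta_h)^{1/2}u\|.
\]
The mass $\|u\|^2$ and the energy $\|u\|_{\dot H^1}^2-\frac12\|u\|_{L^4}^4$ are conserved. They control the norms of order $0$ and $1$ for all times, with constants independent of $h$.

As $h\to0$, DNLS approximates the cubic Schr\"odinger equation on the line (NLS). Consistency and aliasing errors are measured by Sobolev norms, so one would like to know for which $s$ there is an increasing function $\Phi_s$, independent of $h$, such that all solutions satisfy
\begin{equation}\label{unif}
\sup_t\|u(t)\|_{H^s(\hZ)}\le\Phi_s\big(\|u(0)\|_{H^s(\hZ)}\big).
\end{equation}
Three groups of results bear on this question.
\begin{itemize}
\item NLS is completely integrable and satisfies \eqref{unif} for every $s>-1/2$. See Koch and Tataru \cite{KT}, and Killip, Vi\c san and Zhang \cite{KVZ}.
\item For DNLS, Bernier \cite{B} bounded the norm of integer order $n$ by $|t|^{(n-1)/2}$, uniformly in $h$. He used modified energies, in the line of \cite{Bo,St,So}. Chauleur \cite{C} obtained further polynomial bounds and applied them to the continuum limit. These results leave open whether any growth occurs.
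\item NLS has the solitons $e^{i(1+v^2/4)t}Q_v(x-vt)$, where $Q_v(x)=\sqrt2\,e^{ivx/2}\sech x$. On the grid they are observed to slow down, which is known as the Peierls--Nabarro effect. Jenkinson and Weinstein \cite{JW} proved that the associated energy barrier is exponentially small. Bernier and Faou \cite{BF} proved that the solitons persist for times almost $h^{-2}$, and pointed out that a proof of the deceleration was missing. Oxtoby and Barashenkov \cite{OB} derived it formally, for a fixed lattice wave number, by the asymptotics beyond all orders of \cite{SK}. Wright \cite{Wr} discusses the lack of a rigorous theory of such radiating solitary waves and treats a model problem.
\end{itemize}

We show that \eqref{unif} fails for all $s>-1/2$ other than $0$ and $1$.

\begin{theorem}\label{thm1}
Let $s>-1/2$, $s\notin\{0,1\}$ and $\eta>0$. There are $c,C>0$ such that, for every sufficiently small $h$, some solution of \eqref{dnls} and some time $0<T\le e^{C/h}$ satisfy
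\[
\|u(0)\|_{H^s(\hZ)}\le\eta,\qquad \|u(T)\|_{H^s(\hZ)}\ge\eta^{-1}.
\]
If $s>1$, one can require $\|u(T)\|_{H^s(\hZ)}\ge c\,h^{-(s-1)/2}$.
\end{theorem}

This follows from the next theorem, which establishes the Peierls--Nabarro deceleration over an arbitrary range of speeds.

\begin{theorem}\label{thm2}
Let $0<v_1<v_0$. There is $c>0$ such that, for every sufficiently small $h$, there are a solution $u$ of \eqref{dnls}, a time $T=\exp\big((2\pi^2+o(1))/h\big)$ and functions $\gamma,y\in C^2([0,T])$ with the following properties. The speed $v=\dot y$ decreases strictly from $v_0$ to $v_1$. For every $s$, uniformly on $[0,T]$,
\[
u(t)=e^{i\gamma(t)}Q_{v(t)}(\cdot-y(t))+r(t)+O_{H^s(\hZ)}(h),\qquad r(0)=O_{H^s(\hZ)}(h).
\]
The radiation $r(t)$ has its frequencies in $c\,h^{-1/2}\le|\xi|\le c^{-1}h^{-1/2}$, and
\[
\|r(t)\|_{\dot H^1(\hZ)}^2=v_0^2-v(t)^2+O(h).
\]
\end{theorem}

Section 2 collects the tools, and Section 3 proves both theorems. We first comment on the results and the method.
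\begin{itemize}
\item For $s>1$, a growth bound that is uniform in $h$ cannot be better than $(\log t)^{(s-1)/2}$. We do not close the gap with the upper bound of \cite{B}. Nor do we treat the defocusing equation or the final pinning of the soliton.
\item The grid conserves momentum only modulo $2\pi/h$. A moving soliton therefore resonates with linear waves of frequency close to $2\pi/h\pm\sqrt{2\pi v/h}$, and is damped by them in the manner of Soffer and Weinstein \cite{SW}. The coupling is exponentially small. We prove that it does not vanish by using the positivity of the Fourier transform of the profile. Related sign arguments are known for Stokes constants of maps \cite{GS}.
\item The main difficulty is to control the error during the whole deceleration. A direct Gr\"onwall argument loses at least a factor $e^{C/h}$, which is too much. We bound the coupling of the error to the radiation by $h^{-1-\theta}$ times that of the soliton, for any $\theta>0$, and we gain $h^{2/5}$ from dispersion. This reduces the loss to $\exp(O(h^{-0.9}|\log h|))$. No information on the internal modes of the discrete soliton is needed.
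\end{itemize}

\section{Linear estimates and interpolation in a moving frame}

\subsection{Notation}
Constants may depend on $v_0,v_1$, and $h$ is as small as needed. We put
\[
\ep=e^{-\pi^2/h}.
\]
The symbols $\lesssim$, $\sim$, $O$ involve constants independent of $h$. We write $A\lessapprox B$, or $A=\tO(B)$, if $|A|\le\ep^{-o(1)}B$; this absorbs all powers of $h$. For functions, $O$ and $\tO$ refer to the $L^2$ norm $\|\cdot\|$, and $\tS$ to every Schwartz seminorm. The bracket $\la\cdot,\cdot\ra$ is the real $L^2$ product, on $\R$ or on $\hZ$. The position relative to the soliton is $X=x-y$, and $L^2_\pm$ has the norm $\|z\|_\pm=\|\la X\ra^{\pm2}z\|$.

We write $z(X)=\int\widehat z(\xi)e^{iX\xi}d\xi$, call the support of $\widehat z$ the spectrum of $z$, and identify symbols with Fourier multipliers. Thus $-\Delta_h=\Omega(\xi)=4h^{-2}\sin^2(h\xi/2)$. Cutoffs take values in $[0,1]$ and have derivatives bounded uniformly in $h$. The cutoffs $P_j$, $j\in\mathbb Z$, form a partition of unity subordinate to the intervals $(j-1,j+1)$. On functions with spectrum in $|\xi|\lesssim1/h$, restriction to a grid is bounded in $L^2$ and in $L^2_\pm$.

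Let $N(z)=|z|^2z$. Then $N(c+z)=N(c)+\V[c]z+B_c(z)+N(z)$, with
\[
\V[c]z=2|c|^2z+c^2\bar z,\qquad B_c(z)=2c|z|^2+\bar cz^2 .
\]
The parameters are $p=(\omega,v)$, with $m=\sqrt{\omega-v^2/4}$, in the region $v_1/2\le v\le2v_0$, $|m-1|\le h^{1/2}$. Set
\[
D=\Omega(\xi)-v\xi+\omega,\qquad D^0=\xi^2-v\xi+\omega,\qquad \psi=\sqrt2\,me^{ivX/2}\sech(mX).
\]
Then $D^0\psi=N(\psi)$ and $\widehat\psi=2^{-1/2}\sech(a(\xi-v/2))$, where $a=\pi/(2m)$.

The zeros of $D$ in $|\xi|\le31\pi/h$ are $2\pi l/h\pm\sqrt{2\pi lv/h}+O(1)$, $1\le l\le15$. We call the first two $\xi_1<\xi_2$. The third exceeds $2\xi_1+ch^{-1/2}$, and $e^{-a\xi_1}=\ep^{1+o(1)}$. Elementary estimates give
\begin{equation}\label{D1}
D\gtrsim\la\xi\ra^2\ \ (|\xi|\le0.9\xi_1),\qquad
D\gtrsim(\xi_1-|\xi|)(\xi_1-|\xi|+h^{-1/2})\ \ (\xi_1/2\le|\xi|\le\xi_1),
\end{equation}
and, for $h^{-1/2}/2\le|\xi|\le31\pi/h$,
\begin{equation}\label{D2}
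\begin{cases}
|D'|\sim h^{-1/2}\text{ and }\Omega\lesssim h^{-1}&\text{within distance $5$ of a zero,}\\
|D|\gtrsim h^{-1/2}+|D'|&\text{at distance at least $1$ from the zeros.}
\end{cases}
\end{equation}
To prove a bound $\lessapprox e^{-a|\xi|}$ for $|\xi|\lesssim1/h$, it suffices to prove it with each fixed rate $a'<\pi/2$.

\subsection{Linear estimates}
The first lemma is a form of Kato smoothing \cite{Ka}.

\begin{lemma}\label{fast}
On $\R$ or on $\hZ$, let $z$ vanish at $t=-\infty$ and solve, in a moving frame, $i\partial_tz=d(t,\xi)z+F_1+F_2$ with $d$ real. Suppose that $|\partial_\xi d|\ge\nu\ge1$ and $|\partial_\xi^2d|+|\partial_\xi^3d|\lesssim1$ on the support of a cutoff $\chi$. Then, on every half-line $(-\infty,t]$,
\[
\nu^{-1/2}\|\chi z\|_{L^\infty L^2}+\|\chi z\|_{L^2L^2_-}\lesssim\nu^{-1}\|F_1\|_{L^2L^2_+}+\nu^{-1/2}\|F_2\|_{L^1L^2}.
\]
\end{lemma}

\begin{proof}
Two integrations by parts in $\xi$ show that the propagator from $t'$ to $t$, multiplied by $\chi$ or $\chi^2$, has norm $O(\la\nu(t-t')\ra^{-2})$ from $L^2_+$ to $L^2_-$. Apply Young's inequality and the $TT^*$ argument.
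\end{proof}

We need two classical facts on $L^0=D^0-\V[\psi]$. Let $(e^0_l)_{l\le4}=(\psi,i\psi',i\partial_\omega\psi,i\partial_v\psi)$. The matrix $\la ie^0_l,e^0_{l'}\ra$ is invertible. Let $\mathcal Y$ be the orthogonal complement of the $e_l^0$ in $L^2(\R)$.

\begin{proposition}[Weinstein \cite{We}, Kaup \cite{Kp}]\label{classical}
The kernel of $L^0$ is spanned by $i\psi$ and $\psi'$, and $\la L^0z,z\ra\gtrsim\|z\|_{H^1}^2$ on $\mathcal Y\cap H^1$. For $m=1$ and $v=0$, every solution of $i\partial_tz=L^0z$ with data in $\mathcal Y$ has the form
\[
z=(-\partial_X^2+2\tanh X\,\partial_X-\tanh^2X)G+\sech^2X\;\overline G,\qquad G=e^{it(\partial_X^2-1)}G_0,
\]
with $\|G_0\|_{H^2}\sim\|z(t)\|$.
\end{proposition}

By scaling and a Galilean transformation, this flow is bounded on $\mathcal Y$ for all $p$. The $L^4L^\infty$ Strichartz estimate gives
\begin{equation}\label{gain0}
\int_0^\tau\|z\|_-^2\,dt\lesssim\tau^{1/2}\|z(0)\|^2 .
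\end{equation}
Coercivity survives discretization. Suppose that $\varphi-\psi$ and $e_l-e_l^0$ tend to $0$ in the Schwartz space as $h\to0$. Suppose also that a symbol $d$ tends to $D^0$ locally uniformly, with $d\gtrsim\min(\la\xi\ra^2,h^{-1/2})$ on the spectrum of $z$. Then, on $\R$ or on $\hZ$,
\begin{equation}\label{coer}
\la(d-\V[\varphi])z,z\ra\ge c\la dz,z\ra-C\sum\nolimits_l\la z,e_l\ra^2 .
\end{equation}
To see this, split $z$ at a large fixed frequency. On the low part the form converges to that of $L^0$. On the high part $d$ dominates the potential and absorbs the cross terms.

\subsection{Interpolation along the motion}
We shall use the position $y$ of the soliton as a time variable. A lattice field $z(y,x)$ is known, for each fixed $X=x-y$, at the times $y\in\hZ-X$. We interpolate between these times. Call a real kernel $\kappa$ admissible if $\widehat\kappa$ has compact support and $|\kappa^{(l)}(y)|\lesssim e^{-c|y|^{9/10}}$ for all $l$. Define
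\[
\K z(y,X)=h\sum_{y'\in\hZ-X}\kappa(y-y')\,z(y',X+y'),\qquad (y,X)\in\R^2 .
\]
Using a Gevrey cutoff, choose even admissible kernels $\kappa_K(y)=K\kappa_1(Ky)$ such that $\int\kappa_Ke^{-i\lambda y}dy$ equals $1$ for $|\lambda|\le K$ and $0$ for $|\lambda|\ge2K$. The corresponding operator is $\K_K$. A function $U(y,X)$ is called $K$-slow if its $y$-frequencies lie in $[-K,K]$. Its restriction to the grid is $\ul U(y,x)=U(y,x-y)$.

\begin{proposition}\label{interp}
\begin{enumerate}
\item $\K$ is bounded on $L^\infty$, and $\|\K z\|^2\lesssim|\kappa|*\|z\|^2$, also with weights in $X$.
\item $\K$ commutes with $\Omega$ and with functions of $X$, and $\K\partial_y=(\partial_y-\partial_X)\K$. If $e=e(X)$, then $\la\K z,e\ra=\kappa*\la z,\ul e\ra$.
\item If $U$ is $K$-slow, then $\K_K\ul U=U$ and $\int\la\K_Kz,U\ra dy=\int\la z,\ul U\ra dy$.
\item Let $K_0$ be fixed, and let $\chi$ equal $1$ on $|\xi|\le2K_0$ and vanish on $|\xi|\ge\xi_1$. Consider the Shannon interpolation of the frequencies $|\xi|\le2K_0$ of $z-\ul{\chi\K_Kz}$. As a function of $(y,X)$, it has no $y$-frequency in $[-K,K]$.
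\end{enumerate}
\end{proposition}

\begin{proof}
We have $\int dy\,h\sum_x=\int dX\,h\sum_{y\in\hZ-X}$. Hence (1) follows from Cauchy--Schwarz, (2) from the definition, and (3) from the sampling theorem for each $X$. For (4), let $\tilde z(y,\xi)=\frac h{2\pi}\sum_xz(y,x)e^{-i\xi(x-y)}$. By (2), $\widehat{\K z}=\kappa*\tilde z$. On restriction to the grid, no other frequency in the support of $\chi$ is aliased to $|\xi|\le2K_0$. So the function in question has Fourier transform $\tilde z-\kappa_K*\tilde z$.
\end{proof}

A \emph{weight} will mean $\beta=1$ or $\beta(y)=\exp(-(y-y_*)_+^{3/4})$. Convolution with an admissible kernel is bounded in the corresponding weighted spaces. In particular, Bernstein's inequality in $y$ holds there for slow functions. Since $\beta$ is nonincreasing, an estimate that holds on all half-lines, like Lemma \ref{fast}, also holds with the weight: integrate its square against $-d(\beta^2)$.

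\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We construct a profile with an outgoing tail, then the radiation that it emits while slowing down. The remainder is controlled by induction over about $h^{-0.9}$ time intervals.

\subsection{Construction of the profile}
Let $\chi_0$ be a cutoff depending on $|\xi|-\xi_1$, equal to $1$ for $|\xi|\le\xi_1-2$ and to $0$ for $|\xi|\ge\xi_1-1$. We write $z^\vee(\xi)=z(-\xi)$.

\begin{lemma}\label{core}
There is a solution $\varphi$ of $\varphi=\chi_0D^{-1}N(\varphi)$, smooth in $p$, such that
\begin{equation}\label{crudephi}
|\partial(\hp-\widehat\psi)|\lesssim h^2e^{-a'|\xi|}
\end{equation}
for every $a'<\pi/2$ and every derivative $\partial$ in $(\xi,p)$, of any order. Moreover $\hp\ge0$, and $\hp\sim e^{-a|\xi|}$ for $|\xi|\le0.7\xi_1$.
\end{lemma}

\begin{proof}
Work in the algebra of functions with real Fourier transform for which $\la\xi\ra^2e^{a'|\xi|}\partial_\xi^l\hp$ is bounded for $l\le l_0$. The symbol $\chi_0/D-1/D^0$ and its $\xi$-derivatives are $O(h^2)$ on $|\xi|\le0.9\xi_1$ and $O(h^{1/2})$ elsewhere. So $\psi$ is a solution up to $O(h^2)$, and the linearization is close to $(D^0)^{-1}L^0$. This is a compact perturbation of the identity. It is injective, because $i\psi$ and $\psi'$ have imaginary Fourier transforms. The implicit function theorem gives \eqref{crudephi}. Derivatives in $p$ produce negative powers of $h$ only for $|\xi|\ge0.9\xi_1$, where they are absorbed by decreasing $a'$.

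Write the equation as $\hp=\mathcal T\hp$, with $\mathcal Tz=\chi_0D^{-1}z*z*z^\vee$, and put $\eta=\xi-v/2$. If $K$ is large, then $\chi_0/D$ is small on $|\eta|\ge K$. On this set, for $z_1,z_2\ge0$ of bounded $L^1$ norm,
\begin{equation}\label{comp}
(\mathcal T\hp)_-\le\tfrac12\sup\hp_-,\qquad(\mathcal Tz_1-\mathcal Tz_2)_+\le\tfrac12\sup(z_1-z_2)_+ .
\end{equation}
On $|\eta|\le K$ we have $|\hp/\widehat\psi-1|\le A_0h^2$ for some $A_0=A_0(K)$. Hence $\hp\ge0$.

For an even function $q(\eta)$,
\[
\mathcal T(q\widehat\psi)=\chi_0\frac{D^0}D\,\widehat\psi\;\mathbb E\big[q(\eta_1)q(\eta_2)q(\eta_3)\big],
\]
where the law on $\{\sum\eta_i=\eta\}$ has density proportional to $\prod\sech(a\eta_i)$. The excess $\mathsf e=\sum|\eta_i|-|\eta|$ satisfies $\mathbb E\exp\mathsf e\lesssim1$. As $|\eta|\to\infty$, the vector $(\eta_i/\eta)$ becomes uniformly distributed on the simplex. For $K\le|\eta|\le0.8\xi_1$ we have $1\le D^0/D\le1+Ch^2\eta^2$. We construct two barriers on this range.

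The function $q_-=(1-A_0h^2\la\eta\ra^{3/2})_+$ gives a subsolution if $K$ is large. Indeed $\prod(1-t_i)_+\ge1-\sum t_i$ for $t_i\ge0$, and $3\,\mathbb E\la\eta_1\ra^{3/2}/\la\eta\ra^{3/2}\to24/35<1$.

Next let $q_+=\exp(A_0h^2+Ah^2\eta^2)\mathbf 1_{|\eta|\le2\xi_1}$, $\lambda=Ah^2\eta^2\le4\pi^2A$ and $Y=1-\sum\eta_i^2/\eta^2$. This gives a supersolution provided that
\[
\mathbb E\big[e^{-\lambda Y}\mathbf 1_{\max|\eta_i|\le2\xi_1}\big]\le(1+C\lambda/A)^{-1},
\]
where $C$ is independent of $A$. On this event $-\lambda Y\le O(Ah)\mathsf e$, so we may pass to the limit along sequences $h\to0$. If $\lambda\to0$, the left side is at most $1-c\lambda$, since $\mathbb EY\ge2c$ for $|\eta|\ge K$. If $\lambda$ has a positive limit, then $|\eta|\to\infty$. The left side then tends to the Laplace transform of a fixed, almost surely positive variable. For $A$ large, this transform is strictly below $(1+C\lambda/A)^{-1}$ on $(0,4\pi^2A]$. So the inequality holds for small $h$.

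By \eqref{comp} and \eqref{crudephi}, $q_-\widehat\psi\le\hp\le q_+\widehat\psi$ up to an additive error $\tO(\ep^{0.8})$, which comes from $|\eta|\ge0.8\xi_1$. This error is negligible for $|\xi|\le0.7\xi_1$.
\end{proof}

From now on $\V=\V[\varphi]$ and $(e_l)=(\varphi,i\varphi',i\partial_\omega\varphi,i\partial_v\varphi)$. By \eqref{crudephi},
\begin{equation}\label{bins}
\|P_j\V z\|_+\lesssim\sum\nolimits_le^{-a'||j|-|l||}\|P_lz\|_- .
\end{equation}
This will give estimates with losses $\ep^{-o(1)}$. We also need some that lose only an explicit power of $h$, and we get them by comparison with the profile itself. Put
\[
n=\widehat{N(\varphi)},\qquad S=n(\xi_1),\qquad\Psi=\frac nD\mathbf 1_{|\xi|\le\xi_1-1},\qquad\Psi_3=(\Psi+\Psi^\vee)^{*3}.
\]

\begin{lemma}\label{harnack}
We have $S=\ep^{1+o(1)}$. For $|\xi|,|\xi'|\le\xi_1$,
\[
n(\xi)\gtrsim e^{-a|\xi|},\qquad n(\xi')\lesssim e^{a(|\xi|-|\xi'|)_+}n(\xi),\qquad\Psi_3(\xi)\lesssim n(\xi).
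\]
For $|\xi|\ge\xi_1-10$ we have $\Psi_3(\xi)\lesssim Se^{-(|\xi|-\xi_1)/2}$.
\end{lemma}

\begin{proof}
Let $\mathfrak v(u)=\la u\ra e^{-a|u|}$ and $I_z(\xi)=\int\mathfrak v(|\xi|-|\xi'|)z(\xi')d\xi'$. By Lemma \ref{core}, both $\hp*\hp$ and $\hp*\hp^\vee$ are $\gtrsim\mathfrak v$ on $[-\xi_1,\xi_1]$. Single out one factor in $n$, conjugated or not according to the sign of $\xi\xi'$. This gives $n\gtrsim I_{\hp}\gtrsim e^{-a|\xi|}$ for $|\xi|\le\xi_1$. With \eqref{crudephi}, it gives the size of $S$.

In the integrals defining $n$ and $\Psi_3$, the region where two frequencies exceed $0.7\xi_1$ in modulus contributes $\tO(\min(\ep^{1.4},e^{-a|\xi|}))$. This is negligible here and in the next proof. Elsewhere, call $\xi'$ the largest frequency and apply Lemma \ref{core} to the other two. We get $n\lesssim I_{\hp}$ and $\Psi_3\lesssim I_\Psi$.

The function $e^{au}\mathfrak v(u)$ is increasing, which proves the second inequality for $|\xi'|\le|\xi|$. If $|\xi|$ exceeds a large constant and $M$ is the supremum of $n(\xi')$ over $|\xi|\le|\xi'|\le\xi_1$, then
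\[
M\lesssim I_{\hp}(\xi)+M\sup_{|\xi'|\ge|\xi|}\chi_0/D .
\]
So $M\lesssim n(\xi)$; this is trivial for bounded $\xi$. Next, $\Psi-\hp$ is supported in $\xi_1-2\le|\xi|\le\xi_1-1$, where it is $O(h^{1/2}S)$. Hence $I_\Psi\lesssim n$ on $|\xi|\le\xi_1$. Finally $I_\Psi(\xi)\lesssim e^{-(|\xi|-\xi_1)/2}I_\Psi(\xi_1)$ for $|\xi|\ge\xi_1-10$.
\end{proof}

Let $\V^\#z=2\hp*\hp^\vee*z+\hp*\hp*z^\vee$. Then $|\widehat{\V z}|\le\V^\#|\widehat z|$ and $\V^\#\hp=3n$.

\begin{lemma}\label{major}
Let $\theta\in(0,1)$ and $C_0\ge0$, and let $K_1$ be large enough. Let $z\ge0$ be bounded and supported in $\Sigma=\{K_1\le|\xi|\le\xi_1-1\}$.
\begin{enumerate}
\item If $(D-C_0)z\le\V^\#z+|\xi|n$ on $\Sigma$, then $z\lesssim h^{-\theta}|\xi|\Psi$.
\item If $Dz\le\frac13\V^\#z+n$ on $\Sigma$, then $z\lesssim h^{-\theta}\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $K_1\to\infty$ and $h\to0$. Put $\xi_*=\xi_1+h^{-1/2}$ and
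\[
\nu(\xi)=\big(\la\xi\ra/(\xi_*-|\xi|)\big)^{\theta/2},\qquad d=\min(|\xi|,\xi_*-|\xi|).
\]
On $|\xi|\le\xi_1$, the function $\nu$ increases with $|\xi|$, and $\max\nu/\min\nu\lesssim h^{-\theta}$.

Fix $\xi\in\Sigma$ and normalize the integrand of $n(\xi)$ to a probability. Let $\xi'$ be the largest of the three frequencies, let $u=|\xi|-|\xi'|$, and let $|\xi|+\mathsf e$ be the sum of their moduli. Integrating out the two smaller frequencies, and using Lemma \ref{harnack} and \eqref{D1}, we get for $0<\lambda<1/2$
\begin{align*}
\mathbb E\la\mathsf e\ra^2&\lesssim\frac1{n(\xi)}\int\mathfrak v(u)\la u_-\ra^2\hp(\xi')d\xi'\lesssim1,\\
\mathbb P(u\le\lambda d)&\lesssim\int_{u\le\lambda d}\mathfrak v(u)e^{au_+}\frac{\chi_0}D(\xi')d\xi'+o(1)\lesssim\lambda+o(1).
\end{align*}
The last bound uses $D(\xi')\gtrsim d\la u\ra$ for $0\le u\le\lambda d$. Fix $\lambda$ so that this probability is at most $1/2$. If $u>\lambda d$, then $\nu(\xi')\le(1-c)\nu(\xi)$. In all cases $\nu(\xi')\le(1+o(1)\mathsf e)\nu(\xi)$. Therefore $\mathbb E[(1+\mathsf e/|\xi|)\nu(\xi')]\le(1-c/3)\nu(\xi)$, which implies
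\[
\V^\#(|\xi|\nu\hp)\le(1-c/3)|\xi|\nu n,\qquad\tfrac13\V^\#(\nu\hp)\le(1-c/3)\nu n .
\]
Replacing $\hp$ by $\Psi$ costs a relative error $O(h^{1/2})$, as in the previous proof. In case (1), $A=\sup z/(|\xi|\nu\Psi)$ thus satisfies $(1-o(1))A\le(1-c/4)A+1/\min\nu$. This gives the claim, and (2) follows in the same way.
\end{proof}

A $\xi$-derivative of $n$ can be put on any one factor, so $|\partial_\xi^ln|\le\frac13\V^\#|\partial^l_\xi\hp|$. Also $|\partial_pn|\le\V^\#|\partial_p\hp|$, $|\partial_\xi^l(\chi_0/D)|\lesssim1/D$ and $|\partial_p(\chi_0/D)|\lesssim\la\xi\ra/D$. Lemma \ref{major} and induction on $l$ give, for every $\theta>0$,
\begin{equation}\label{sharp}
|\partial_\xi^l\hp|\lesssim h^{-\theta}\Psi,\qquad|\partial_p\hp|\lesssim h^{-1-\theta}\Psi .
\end{equation}
We now fix $\theta=1/100$. The defect $f=(1-\chi_0)N(\varphi)=N(\varphi)-D\varphi$ satisfies
\begin{equation}\label{defect}
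\|\la X\ra^lf\|\lesssim h^{-\theta}S,\qquad\|\la X\ra^l\partial_pf\|\lesssim h^{-1-2\theta}S .
\end{equation}
This follows from Lemma \ref{harnack}, once $\partial_\xi^l$ and $\partial_p$ are put on different factors.

We correct the defect by an outgoing wave. Let $\chi_1$ be a cutoff equal to $1$ on $2h^{-1/2}\le|\xi|\le2\xi_1$ and supported in $h^{-1/2}\le|\xi|\le2\xi_1+1$. By \eqref{D2}, $\mathcal G=\chi_1(D-i0)^{-1}$ maps $L^2_+$ to $L^\infty$ with norm $O(h^{1/2})$. So we can solve
\[
F=f+\V w,\qquad w=\mathcal GF .
\]
For $\iota=1,2$, extract the pole of $\widehat w$ at $\xi_\iota$ by setting
\[
\widehat\rho_\iota=\frac{\widehat F(\xi_\iota)\,\chi_*(\xi-\xi_\iota)}{D'(\xi_\iota)(\xi-\xi_\iota)-i0},
\]
where $\chi_*$ is a fixed cutoff, equal to $1$ near $0$ and supported in $[-1,1]$. Define
\begin{gather*}
\rho=\rho_1+\rho_2,\qquad\phi=\varphi+w-\rho,\qquad f_\iota=D\rho_\iota,\qquad\rho^*_\iota=(\partial_X-i\xi_\iota)\rho_\iota,\\
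R=N(\phi+\rho)-N(\rho)-D\phi-f_1-f_2,\\
\Gamma_\iota=2\la if_\iota,\rho_\iota\ra=4\pi^2|\widehat F(\xi_\iota)|^2/|D'(\xi_\iota)|,\qquad\Gamma=\Gamma_1+\Gamma_2 .
\end{gather*}

\begin{proposition}\label{profile}
The functions $\phi-\varphi$, $f_\iota$, $\rho_\iota^*$ and their $p$-derivatives are $\tS(\ep)$. Moreover
\begin{gather*}
\|w\|_\infty+\|\rho_\iota\|_\infty+\|\rho_\iota^*\|_{L^1}\lesssim S,\qquad\|P_jw\|_-\lessapprox\ep e^{-a||j|-\xi_1|},\\
R=\tS(\ep^2),\qquad\partial_pR=\tS(\ep),\qquad\Gamma\sim h^{1/2}S^2,\qquad|\partial_p\Gamma|\lesssim h^{-5/4}\Gamma,\\
2\la R,i\varphi\ra=\Gamma+\tO(\ep^3),\qquad2\la R,\varphi'\ra=\xi_1\Gamma_1+\xi_2\Gamma_2+\tO(\ep^3).
\end{gather*}
\end{proposition}

\begin{proof}
By \eqref{defect}, $\|\la X\ra^lF\|\lesssim h^{-\theta}S$ and $\|w\|_\infty\lesssim h^{1/2-\theta}S$. Hence $\widehat F(\xi_1)=(1+o(1))S$ and $|\widehat F(\xi_2)|\lesssim S$. This gives the size of $\Gamma$, $\rho_\iota$ and $\rho_\iota^*$.

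All spectra lie in $|\xi|\lesssim1/h$, and $p$-derivatives of $\mathcal G$ cost only powers of $h$ and $\la X\ra$. This gives the bounds $\tS(\ep)$. For the first derivative, \eqref{D2} and $|\partial_p\xi_\iota|\lesssim h^{-1/2}$ give $|(\partial_p\mathcal G)z|\lesssim h^{-1}\la X\ra\|\la X\ra^3z\|$. Thus $\|\partial_pF\|_+\lesssim h^{-1-2\theta}S$, and the bound on $\partial_p\Gamma$ follows.

We have $\|P_jw\|_-\lesssim h^{1/2}\|P_j(f+\V w)\|_+$. Multiply by $e^{a''||j|-\xi_1|}$ with $a''<a'$, use \eqref{bins}, and take the supremum over $j$. This proves the bound on $P_jw$. It implies $(1-\chi_1)F=\tS(\ep^2)$, and
\[
R=B_\varphi(w)+N(w)-N(\rho)+(1-\chi_1)F .
\]
Finally, pair the definition of $R$ with $i(\phi+\rho)$ and with $(\phi+\rho)'$. By gauge and translation invariance, the nonlinear terms contribute $\tO(\ep^3)$. The others reduce to $-\sum\la f_\iota,i\rho_\iota\ra=\Gamma/2$ and to $-\sum\la f_\iota,\rho_\iota'\ra=\sum\xi_\iota\Gamma_\iota/2$.
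\end{proof}

\subsection{Construction of the solution and of its radiation}
Let $\mathcal M=(\la e_l,\partial_{p_{l'}}\varphi\ra)_{l,l'\le2}$. Up to $O(h^2)$, this is the Jacobian of $p\mapsto(2m,-mv)$. The balance of mass and momentum defines a vector field $G(p)$ by
\[
\mathcal MG=\tfrac12(-\Gamma,\ \xi_1\Gamma_1+\xi_2\Gamma_2).
\]
Put $\g=\Gamma/h=\ep^{2+o(1)}$, so that $S^2\sim h^{1/2}\g$. Along $G$,
\begin{equation}\label{law}
\dot v=-(\pi+o(1))\g,\qquad\dot m=O(h\g).
\end{equation}

We take $(\dot\gamma,\dot y)=p(t)$, with $m(0)=1$, $v(0)=v_0$ and $\gamma(0)=y(0)=0$. Let $\vartheta(t)$ be a fixed cutoff in the variable $\ep^{3/2}t$, equal to $0$ for $t\le-2\ep^{-3/2}$ and to $1$ for $t\ge-\ep^{-3/2}$. For $t\le0$ we let $\dot p=\vartheta(t/3)G(p)$. Negative times only serve to prepare the data.

Let $\Pi_\iota$ be a fixed cutoff in the variable $(-1)^\iota h^{1/2}(\xi-2\pi/h)$, with compact support in $(0,\infty)$, equal to $1$ on $[\xi_\iota-2,\xi_\iota+2]$ for all $p$. The radiation is $r=r_1+r_2$, where $r_\iota$ vanishes for very negative times and solves, on $\R$,
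\begin{equation}\label{eqr}
(i\partial_t-\Omega)r_\iota+\Pi_\iota N(r_\iota)=-\vartheta e^{i\gamma}f_\iota(X).
\end{equation}
For $t\ge0$, we define the solution $u$ of \eqref{dnls} and the remainder $\zeta$ by
\[
u=e^{i\gamma}(\phi(X)+\zeta)+r\quad\text{on }\hZ,\qquad\zeta(0)=0 .
\]
Exact orthogonality conditions on $\zeta$ would make $p$ too rough. We use a slow feedback instead. With $\mathbf a=(\la\zeta,e_l\ra)_{l=1,2}$, $\mathbf b=(\la\zeta,e_l\ra)_{l=3,4}$ and $\sigma=\ep^{0.6}$, let
\begin{equation}\label{feedback}
\dot p=G(p)+\mathcal M^{-1}\mathbf g,\qquad\dot{\mathbf g}=-3\sigma\mathbf g+3\sigma^2\mathbf a+\sigma^3\mathbf b,\qquad\mathbf g(0)=0 .
\end{equation}
Together these equations form a locally well posed differential system. Put $\delta=\ep^{0.999}$. Let $[0,T]$ be the largest interval on which $v\ge v_1$ and
\begin{equation}\label{boot}
\|\zeta\|\le\delta,\quad|\mathbf a|+|\mathbf b|\le\ep,\quad|\mathbf g|\le\ep^{2.2},\quad\|\mathbf g\|_{L^2}\le\ep^{1.58},\quad\|\dot{\mathbf g}\|_{L^1}\le\ep .
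\end{equation}
On this interval \eqref{law} remains true. Hence $m=1+O(h)$, $T\lessapprox\ep^{-2}$, $\int_0^T\g\lesssim1$ and $\|\ddot p\|_{L^1}\lessapprox\ep$. Our goal is to improve \eqref{boot}.

\begin{proposition}\label{rad}
We have $\|r(0)\|\lessapprox\ep^{1/4}$. On $[0,T]$,
\begin{gather*}
\|r_\iota\|_\infty^2\le\g,\qquad\|(1-\Pi_\iota)N(r_\iota)\|\lessapprox\ep^3,\\
|e^{-i\gamma}r_\iota-\rho_\iota(X)|\lessapprox\ep^3\la X\ra^3,\qquad|r_1r_2|\lessapprox\ep^2\la X\ra^{-1}.
\end{gather*}
\end{proposition}

\begin{proof}
We treat $r_1$, which moves to the left, and drop the index from $r,\rho,\rho^*,\Pi$. The proof for $r_2$ exchanges left and right. We assume $\|r\|_\infty^2\le\g$ and improve this bound. As in modified scattering \cite{HN}, we combine a vector field with transport along rays.

\emph{Behavior near the source.} The group velocities on the support of $\Pi$ are at most $-ch^{-1/2}$, and $y$ increases. By nonstationary phase, the linear wave emitted at time $t-\tau$ is $\lessapprox\ep\la|X|+\tau\ra^{-l}$ in $X\ge-\tau$ at time $t$, for every $l$. It is $\lessapprox\ep$ everywhere. The same holds for the integrand in $\rho=i\int_0^\infty e^{-i\tau D}f_1\,d\tau$. For $t\ge0$ and $\tau\le1/\ep$, the difference between the two integrands gains a factor $\ep^2\la\tau\ra^2$, because $|\dot p|\lessapprox\ep^2$.

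Similarly, the kernel of $\Pi e^{-i\tau\Omega}$ is $\lessapprox1$, and decays rapidly in $\tau+|x|$ for $x\ge-\tau$. Put $\Lambda=\sup\la X_+\ra^l|r|$, with $l\ge1$. The nonlinear Duhamel term is then $\lessapprox\Lambda^3\la X_+\ra^{-l}\la X_-\ra^2$. So $\Lambda\lessapprox\ep+\Lambda^3$, and by continuity
\begin{equation}\label{near}
|r|\lessapprox\ep\la X_+\ra^{-l},\qquad|e^{-i\gamma}r-\vartheta\rho|\lessapprox(\ep^3+\ep^{5/2}\mathbf 1_{t<0})\la X\ra^3 .
\end{equation}
This proves the last two claims. It also gives $\frac d{dt}\|r\|^2\le2\g\|r\|^2+\tO(\ep^2)$. Hence $\|r\|\lessapprox1$ and $\|r(0)\|\lessapprox\ep^{1/4}$.

\emph{Rays.} Extend $\mathbf g$ by zero after $T$. Let $\bar\xi$ be the convolution of $\xi_1(p(\cdot))$ with an even nonnegative bump of width $1/\ep$ and integral $1$. By \eqref{law} and \eqref{boot},
\[
0\le\dot{\bar\xi}\lesssim h^{-1/2}\g,\quad\|\bar\xi-\xi_1\|_{L^2}\lessapprox\ep^{0.58},\quad\|\ddot{\bar\xi}\|_{L^2}\lessapprox\ep^{2.58},\quad|\ddot{\bar\xi}|\lessapprox\ep^{3.2},
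\]
and $\dot{\bar\xi}\sim h^{-1/2}\g$ near the support of $\vartheta$. Define $t'(t,x)$ and $k(t,x)$ by
\[
x=y(t')+(t-t')\Omega'(\bar\xi(t')),\qquad k=\bar\xi(t').
\]
This is possible for $t'\le t+\ep^{-1.3}$, where $J=\partial x/\partial t'\sim h^{-1/2}+(t-t')_+\dot{\bar\xi}(t')$. Further to the right we let $k$ become constant. By \eqref{near}, the errors so created are $O(\ep^{10})$.

We have $k_t+\Omega'(k)k_x=0$ and $k_x=\dot{\bar\xi}(t')/J$. One more differentiation gives $\|k_{xx}\|\lessapprox\ep^{2.58}$ and $|t'_{xx}|\lessapprox\ep^{1.2}$. By Proposition \ref{profile}, $1/\g$ is Lipschitz in time with constant $O(h^{-5/4})$. So $\g(t')/(1+(t-t')_+\g(t'))\lesssim h^{-5/4}\g(t)$, and
\begin{equation}\label{rays}
0\le k_x\lesssim h^{-5/4}\g(t),\qquad\Gamma(t')/J\lesssim h^{1/4}\g(t)\quad\text{for $t'$ near the support of $\vartheta$}.
\end{equation}

\emph{The vector field.} Let $\mathcal D=\partial_x-ik$. For a multiplier $\mu$ with convolution kernel $\tilde\mu$, write
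\[
\mu z-\mu(k)z=\int\tilde\mu(x')\big[z(x-x')-e^{-ik(x)x'}z(x)\big]dx' .
\]
The fundamental theorem of calculus then gives
\begin{equation}\label{freeze}
|\mu z-\mu(k)z|\le\mu_1*|\mathcal Dz|+\|k_x\|_\infty\,\mu_2*|z|,
\end{equation}
with rapidly decreasing kernels such that $\|\mu_l\|_{L^1}\le\|x^l\tilde\mu\|_{L^1}$. Taylor's formula gives
\[
[i\partial_t-\Omega,\mathcal D]r=k_x(\Omega'-\Omega'(k))r+\tO(\ep^{3.58}).
\]
Near the support of $\Pi$ we can write $\Omega'=2(\xi-2\pi/h)+\mu$ with $\|x\tilde\mu\|_{L^1}\lesssim h$. So the main part of the commutator is $-2ik_x\mathcal Dr$. Furthermore $|\mathcal DN(r)|\le3|r|^2|\mathcal Dr|$, $[k,\Pi]N(r)=\tO(\ep^4)$, and $(\partial_X-i\xi_1)f_1=D\rho^*$. It follows that $q=\mathcal Dr-\vartheta e^{i\gamma}\rho^*(X)$ solves
\[
(i\partial_t-\Omega)q=-2ik_xq+F_1+F_2,
\]
where
\[
\|F_1\|_{L^2L^2_+}\lessapprox\ep^{1.58},\qquad\|F_2\|\le Ch^{-1/4}\g\|q\|+\tO(\ep^{3.58}).
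\]
Here $F_1$ collects the terms $(k-\xi_1)f_1$ and $\dot\vartheta\rho^*$, and localized terms of size $\tO(\ep^3)$ involving $\rho^*$.

If $\tilde\Pi$ is a slightly wider cutoff, then $(1-\tilde\Pi)q=\tO(\ep^2)$. We may therefore replace $q$ and $F_1$ by $\tilde\Pi q$ and $\tilde\Pi F_1$. Subtract the free Duhamel integral of $F_1$, which is $\tO(\ep^{1.58})$ by Lemma \ref{fast}. Since $k_x\ge0$, the $L^2$ estimate for the difference has Gr\"onwall factor $\exp(Ch^{-1/4})\lessapprox1$. Thus $\|q\|\lessapprox\ep^{1.58}$ and $\|\mathcal Dr\|\lessapprox\ep$. Now \eqref{freeze} with $\mu=\Pi$ gives $\|(1-\Pi)N(r)\|\lessapprox\ep^3$.

\emph{Transport of the density.} Let $L=\ep^{-1.1}$ and $\Upsilon=\Upsilon_0((t'-t_0)/L)$, with a fixed bump $\Upsilon_0\ge0$. By \eqref{eqr} and \eqref{near},
\[
\frac d{dt}\int\Upsilon|r|^2=\Upsilon(t,y)\vartheta^2\Gamma_1+\la\Upsilon_x(\Omega'-\Omega'(k))r,r\ra+\tO(\ep^2/L+\ep^4L^{1/2}).
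\]
By \eqref{freeze}, the middle term is $\lessapprox L^{-1}\ep(L^{1/2}\ep^{1.58}+\ep)\lesssim\ep^{3.1}$. So $\int\Upsilon|r|^2\lesssim L\Gamma(t_0)+\tO(\ep^{1.1})$, and the first term is absent when $t_0$ is away from the support of $\vartheta$. Since $\int\Upsilon\,dx\sim LJ$, \eqref{rays} gives $|r|^2\lesssim h^{1/4}\g$ at some point of the support of $\Upsilon$. On that support $|r|$ varies by at most $\int|\mathcal Dr|\lesssim S+\ep^{1.02}$. As $t_0$ is arbitrary, $\|r\|_\infty^2\lesssim h^{1/4}\g$. This closes the argument.
\end{proof}

\subsection{The equation for the remainder}
Put $\ell=\ep^{-1/50}$ and
\begin{gather*}
\V_1z=4\operatorname{Re}(\bar\varphi w)z+2\varphi w\bar z,\qquad R_1=R+i\dot p\cdot\partial_p\phi,\\
\B(z)=B_\varphi(z)+\mathbf 1_{|X|\le\ell}\big(B_w(z)+N(z)\big).
\end{gather*}
Then $\|\V_1z\|_+\lesssim S\|z\|_-$, $R_1=\tS(\ep^2)$ and $\|\partial_tR_1\|_{L^1L^2}\lessapprox\ep$, the derivative being taken at fixed $X$. Pointwise, $\B$ is the gradient of a real polynomial in $z$.

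\begin{lemma}\label{rem}
On $[0,T]$,
\begin{equation}\label{eqz}
i\partial_t\zeta=(\Omega+\omega-\V-\V_1)\zeta-\B(\zeta)-R_1+E,
\end{equation}
where $\|E\|\lessapprox\delta^3$, and $\|E\|\le C\g\|\zeta\|+e(t)$ with $\|e\|_{L^2}\lessapprox\ep^2$. Moreover
\begin{equation}\label{short}
\|\zeta(t)\|\lesssim h^{-1}\|\zeta(t_0)\|+\ep\qquad\text{if }|t-t_0|\le h^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $c=\phi+e^{-i\gamma}r$. By \eqref{eqr}, the definition of $R$ and Proposition \ref{rad},
\[
i\partial_t\zeta=(\Omega+\omega)\zeta-N(c+\zeta)+N(c)-R_1+\tO(\ep^3).
\]
We have $\|c-\varphi\|_\infty^2\lesssim\g$ and $|c-\varphi-w|\lessapprox\ep^3\la X\ra^3$. Expanding gives \eqref{eqz}, with $e\lessapprox\ep^3+\delta^2\|\zeta\|_{L^\infty(|X|\ge\ell)}$.

Consider an interval of length $h\ell/10$. Group velocities are at most $2/h$, so the Duhamel integral of $\V\zeta$ is $O(\ep^2)$ in $|X|\ge\ell$. The other forcing terms are $\tO(\delta^2)$. The free lattice flow maps $L^2$ to $L^6L^\infty$, with norm at most a power of $1/h$ \cite{StK}. So $\zeta$ is $\tO(\delta)$ in $L^6L^\infty(|X|\ge\ell)$ on this interval. Summing over intervals, $\|e\|_{L^2}\lessapprox\ep^2+\ep^{-1}\delta^3\ell^{-1/6}\lessapprox\ep^2$.

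For \eqref{short}, let $\mathcal J=h^{-1}\sin(h\xi)$ and $\mathcal Q=\la(\Omega+\omega-v\mathcal J-\V)\zeta,\zeta\ra$. View $\V$ as a field of symmetric real matrices. Then
\[
\dot{\mathcal Q}=v\la\V'\zeta,\zeta\ra-v\sum\nolimits_x\big(\V(X+h)-\V(X)\big)\zeta(x)\cdot\zeta(x+h)+\tO(\delta^3).
\]
For symmetric $A$ we have $2Az\cdot z'=Az\cdot z+Az'\cdot z'-A(z-z')\cdot(z-z')$. So the first two terms cancel up to $O(h^2\|\zeta\|_{H^1}^2)$. Conclude by \eqref{coer}, \eqref{boot} and Gr\"onwall's inequality.
\end{proof}

We now take $y$ as time and put $\alpha=1/v$. A \emph{step} is an interval $I=[y_0,y_1]$ on which $v$ decreases by at most $h^{0.9}$. We cover $[0,y(T)]$ by $O(h^{-0.9})$ steps. On a step, the zeros of $D$ listed in Section 2 move by $O(h^{0.4})$, and
\begin{equation}\label{step}
\|\g\|_{L^1(I)}\lesssim h^{0.9},\qquad\|S\|_{L^2(I)}\lesssim h^{0.7}.
\end{equation}

Fix a step. Multiply $\zeta$ and $R_1$ by a cutoff supported in $I$ and equal to $1$ on $[y_0+1,y_1-1]$. Extend $p$ so that it is constant at distance $1$ from $I$. We keep the same names. Then \eqref{eqz} holds for all $y$. The term $E$ now contains in addition $O(\|\zeta(y_0)\|+\ep)$ on the first unit interval and $O(\delta)$ on the last. For any admissible kernel, $Z=\K\zeta$ solves
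\begin{equation}\label{eqZ}
i\partial_yZ=\alpha(D-\V-\V_1)Z-\K\alpha\big(\B(\zeta)+R_1-E\big)+\mathcal C,
\end{equation}
where $\mathcal C=[\K,\alpha(\Omega+\omega-\V-\V_1)]\zeta$. This commutator is due only to the variation of $p$. It is $\tO(\ep^2\delta)$ and decays rapidly away from $I$. We put $\ep_1=\delta^2/\ep=\ep^{0.998}$.

\begin{lemma}\label{crude}
For $|j|\le10\pi/h$ we have $\|P_jZ\|_{L^2L^2_-}\lessapprox\ep^{-1}\delta e^{-a|j|}+\ep_1$.
\end{lemma}

\begin{proof}
Write \eqref{eqZ} in any way as $i\partial_yZ=\alpha DZ+F_1+F_2$. For a weight $\beta$ and $h^{-1/2}\le|j|\le30\pi/h$, we claim that
\begin{equation}\label{bin}
\|\beta P_jZ\|_{L^2L^2_-}\lesssim h^{1/2}\|\beta P_jF_1\|_{L^2L^2_+}+
\begin{cases}h^{1/4}\|\beta P_jF_2\|_{L^1L^2},\\ \|\beta F_2\|_{L^2L^2}.\end{cases}
\end{equation}
The first line applies when $j$ is within distance $3$ of a zero of $D$ at $y_0$, and follows from Lemma \ref{fast}. The second applies otherwise. To prove it, divide by $\alpha D$ using \eqref{D2}, and absorb $\partial_yP_jZ$ by Bernstein's inequality.

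With $b_j=\|P_jZ\|_{L^2L^2_-}$, \eqref{bin} and \eqref{bins} give
\[
b_j\le Ch^{1/2}\sum\nolimits_le^{-a'||j|-|l||}b_l+\tO(\ep_1)
\]
in this range. For all $j$ we have $b_j\lessapprox\delta/\ep$. Compare $b_j$ with a multiple of $\ep^{-1}\delta(e^{-a''|j|}+e^{-a''(30\pi/h-|j|)_+})+\ep_1$, where $a''<a'$.
\end{proof}

\subsection{Local decay away from the slow modes}

\begin{lemma}\label{decay}
There is a constant $K_*$ with the following property. Let $K\ge K_*$ be fixed, and let $\chi$ be a cutoff equal to $1$ on $|\xi|\le1/h$ and to $0$ on $|\xi|\ge\xi_1$. Suppose that $z=\zeta-\ul{\chi\K_K\zeta}$ solves $i\partial_yz=\alpha(\Omega+\omega-\V)z+F_1+F_2$. Then, for every weight,
\[
\|\beta z\|_{L^\infty L^2\cap L^2L^2_-}\lesssim\|\beta F_1\|_{L^2L^2_+}+\|\beta F_2\|_{L^1L^2\cap L^2L^2}.
\]
\end{lemma}

\begin{proof}
We first work on a half-line, without weight. Put $\mathcal F=\|F_1\|_{L^2L^2_+}+\|F_2\|_{L^1L^2}$ and $\mathcal X=\|z\|_{L^2L^2_-}+\mathcal F$. The mass identity gives $\|z\|_{L^\infty L^2}\lesssim\mathcal X$. Let $\chi^\circ$ be an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For a large constant $K_0$, split $z$ by means of $\chi^\circ(\xi/K_0)$ and $\chi^\circ((\xi-\pi/h)/K_0)$ into a low, a middle and a top part. By Lemma \ref{fast}, the middle part is $O(K_0^{-1}\mathcal X+\mathcal F)$ in $L^2L^2_-$.

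\emph{The top part.} These waves can travel with the soliton, but they feel it as a repulsive potential. For a constant $M$, let $z_M(y,X)$ be the Shannon interpolation of $\chi^\circ(\xi/M)\big((-1)^{x/h}z\big)$. Commuting the cutoff with $\V$ gives
\[
i\partial_yz_M=\alpha(4h^{-2}+\omega-H)z_M-\alpha\varphi^2\bar z_M+F_3+(F_1+F_2)_M,
\]
where $H=\Omega+v\xi+V$, $V=4\sech^2X$ and $\|F_3\|_+\le(C/M+o(1))\|z\|_-$.

We differentiate $\la Az_M,z_M\ra$ for two symmetric operators $A$. In both cases the term $\varphi^2\bar z_M$ contributes $\alpha\operatorname{Re}\mathfrak q$, where $\mathfrak q$ is a localized complex quadratic form in $z_M$. By the equation, $\partial_y\mathfrak q+8i\alpha h^{-2}\mathfrak q$ has $L^1$ norm $O_M(\mathcal X^2)$. So this contribution integrates to $O_M(h^2\mathcal X^2)$. Taking $A=1$ and $M=K_0^2$, we find
\begin{equation}\label{topmass}
\sup\|z_{K_0}\|^2\le\sup\|z_{K_0^2}\|^2\lesssim K_0^{-2}\mathcal X^2+\mathcal X\mathcal F .
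\end{equation}

Next take $M=K_0$ and write $U=z_{K_0}$. Let $\xi_c=O(1)$ solve $\Omega'(\xi_c)=-v$, and put
\[
\mathsf B=-i\partial_X-\xi_c,\qquad\varsigma=L\arctan(X/L),\qquad A=\varsigma\mathsf B+\mathsf B\varsigma .
\]
The form of $i[\mathsf B^2+V,A]$ is
\begin{equation}\label{virial}
4\int\varsigma'|\mathsf BU|^2-\int\varsigma'''|U|^2-2\int\varsigma V'|U|^2 .
\end{equation}
Let $\tilde U=e^{-i\xi_cX}U-U(0)$. Expanding $\int\varsigma'|\tilde U'-\tilde U/X|^2\ge0$ gives $\int\varsigma'|\mathsf BU|^2\ge2L^{-2}\int\varsigma'^2|\tilde U|^2$. Since $|\varsigma'''|\le6L^{-2}\varsigma'^2$ and $|U|^2\le\frac76|\tilde U|^2+7|U(0)|^2$, we get
\[
\int|\varsigma'''||U|^2\le\frac72\int\varsigma'|\mathsf BU|^2+\frac CL|U(0)|^2 .
\]
The first and third terms of \eqref{virial} are nonnegative, and together they control $|U(0)|^2$ uniformly in $L\ge1$. So for a large absolute constant $L$, \eqref{virial} is $\gtrsim\|\la X\ra^{-1}\mathsf BU\|^2+\|U\|_-^2$.

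On the spectrum of $U$ we have $H=\mathrm{const}+\mathsf B^2(1+\mu)+V$, with $\mu=O(h^2)$ in $C_c^\infty$. The correction to \eqref{virial} is
\[
2\la\mu\mathsf BU,\mathsf B(\varsigma'U)\ra+2\la i[\mu,\varsigma]\mathsf B^2U,\mathsf BU\ra+2\la\mu\varsigma'\mathsf BU,\mathsf BU\ra .
\]
It is $O_{K_0}(h^2)$ times the same lower bound. The term $\partial_yA$ contributes $o(\mathcal X^2)$ by \eqref{step}. The boundary term is $O(K_0\sup\|U\|^2)$, which we bound by \eqref{topmass}. Altogether,
\[
\|U\|_{L^2L^2_-}\le CK_0^{-1/2}\mathcal X+C_{K_0}\mathcal F .
\]

\emph{The low part.} Fix $K_0$ large, and let $z_0(y,X)$ be the Shannon interpolation of the low part. We have proved $\mathcal X\lesssim\|z_0\|_{L^2L^2_-}+\mathcal F$ on all half-lines, hence also with the weight. By Proposition \ref{interp}(4), $z_0=z_0-\kappa_{K/2}*z_0$. Therefore
\[
\|\beta z_0\|_{L^2L^2_-}\lesssim K^{-1}\|\beta\partial_yz_0\|_{L^2L^2_-}\lesssim K^{-1}\big(\|\beta z\|_{L^2L^2_-}+\|\beta(F_1+F_2)\|_{L^2L^2}\big),
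\]
with constants independent of $K$. For $K$ large, the first term on the right is absorbed.
\end{proof}

\subsection{Control of the remainder by induction}

\begin{proposition}\label{induc}
On each step, the remainder (before truncation) satisfies
\[
\sup_I\|\zeta\|\le h^{-4}\big(\|\zeta(y_0)\|+\ep^{0.9993}\big).
\]
\end{proposition}

\begin{proof}
Let $\tau=h^{-3/2}$. By \eqref{short} we may assume $|I|\ge3\tau$. Set
\[
\N=\sup_{[y_0,y_1-\tau]}\|\zeta\|+h^{-2}\big(\|\zeta(y_0)\|+\ep^{0.9993}\big),\qquad\beta=\exp\big(-(y-y_1+\tau)_+^{3/4}\big).
\]
We shall prove that the supremum is $O(h^{1/20}\N)$. With \eqref{short} on $[y_1-\tau,y_1]$, this gives the proposition.

Quantities $\tO(\ep)$ are negligible against $h^{10}\N$, and quantities $\tO(\ep\delta)$ against $h^{10}\N^2$. Since $\beta(y_1-1)\le\ep$, the truncation at $y_1$ is negligible. For every admissible kernel, \eqref{eqZ} gives
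\begin{equation}\label{ell}
\|\K\zeta\|+\|D\K\zeta\|\lesssim\N\qquad(y\le y_1-2\tau).
\end{equation}
In terms that carry a factor $S$ or $\g$, the times outside $[y_0,y_1-2\tau]$ are negligible. We write $\|\cdot\|_{\beta,\pm}=\|\beta\,\cdot\|_{L^2L^2_\pm}$.

Take $K=6K_*$. Let $\chi$ be an even cutoff, independent of $y$, equal to $1$ on $|\xi|\le\xi_1-4$ and to $0$ on $|\xi|\ge\xi_1-2$. Put
\[
Z=\K_K\zeta,\qquad Y=\chi Z .
\]
We shall bound $\zeta-\ul Y$ by local decay and $Y$ by its energy.

\medskip
\emph{1. The nonlinear term.} Let $Z^\flat$ be $\K_{K/6}\zeta$ with a cutoff to $|\xi|\le1.8\pi/h$. Let $Z^\circ$ be $Z^\flat$ with a further cutoff to $|\xi|\le\pi/(2h)$. Both cutoffs have transitions of unit width, and both functions are $K/3$-slow. Put $\zeta^\sharp=\zeta-\ul{Z^\flat}$.

By Lemma \ref{crude} and \eqref{bins}, the commutator of $\V$ with the first cutoff contributes $\tO(\ep^{-0.1}\delta)$ in $L^2L^2_+$ to the equation for $\zeta^\sharp$. The other forcing terms are $\tO(\ep_1)$. Lemmas \ref{decay} and \ref{crude} give
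\begin{equation}\label{zs}
\|\zeta^\sharp\|_{L^2L^2_-}\le\ep^{0.89},\qquad\|Z^\flat-Z^\circ\|_{L^2L^2_-}\lessapprox\ep^{-3/4}\delta .
\end{equation}
All these functions are $\tO(\delta)$ in $L^\infty$. Hence
\begin{equation}\label{B1}
\|\B(\zeta)-\ul{B_\varphi(Z^\circ)}\|_{L^2L^2_+}\le\ep^{1.24}.
\end{equation}
By Proposition \ref{interp}(3), $\K_K\alpha\ul{B_\varphi(Z^\circ)}=\alpha B_\varphi(Z^\circ)+\tO(\ep^2\delta^2)$, the error being localized. The spectrum of $Z^\circ$ and \eqref{crudephi} give
\begin{equation}\label{B2}
|\widehat{B_\varphi(Z^\circ)}|\le\ep^{0.4}\|Z^\circ\|e^{-a|\xi|},\qquad\|(1-\chi)B_\varphi(Z^\circ)\|_{L^2L^2_+}\le\ep^{1.3}.
\end{equation}

\medskip
\emph{2. The other forcing terms.} Equation \eqref{eqZ} becomes
\begin{equation}\label{eqZ2}
i\partial_yZ=\alpha(D-\V)Z-\alpha B_\varphi(Z^\circ)+F_1+F_2,\qquad F_2=\K_K\alpha E+\mathcal C .
\end{equation}
The main part of $F_1$ is $-\alpha\V_1Z$. By \eqref{step} and Lemma \ref{rem},
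\[
\|F_1\|_{\beta,+}\lesssim h^{0.7}\N,\quad\|\beta F_2\|_{L^2L^2}\lesssim h^2\N,\quad\|\beta E\|_{L^1L^2}+\|\beta\K_K\alpha E\|_{L^1L^2}\lesssim h^{0.9}\N .
\]
Let $\K'$ have the kernel $y\kappa_K(y)$. Since $\|\ddot p\|_{L^1}\lessapprox\ep$, Taylor's formula gives $\mathcal C=-(\partial_y\alpha)\Omega\K'\zeta+O(\g\N)$, up to a term that is negligible in $L^1L^2$. Near the zeros of $D$ we have $\Omega\lesssim h^{-1}$. On the support of $\chi$ we have $\Omega\lesssim h^{-1/2}D$ by \eqref{D1}. With \eqref{ell}, this yields
\begin{equation}\label{F2}
\|\beta P_jF_2\|_{L^1L^2}\lesssim h^{-0.1}\N\ \text{ for $j$ near a zero},\qquad\|\beta\chi F_2\|_{L^1L^2}\lesssim h^{0.4}\N .
\end{equation}

\medskip
\emph{3. The gain from dispersion.} Let $\chi_2=\chi^\circ(\xi/K_1)$, with $K_1$ a large constant. We claim that
\begin{equation}\label{gain}
\|S\chi_2Z\|_{\beta,-}\lesssim h^{0.7}h^{0.4}\N .
\end{equation}
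For $y\le y_1-2\tau$, the last three terms of \eqref{eqZ2} are $O(h^2\N)$. By \eqref{ell} and \eqref{D1}, $Z$ and $\partial_yZ$ are $O(\N)$ in $H^2$ on the frequencies $|\xi|\le3/h$. By \eqref{eqZ2}, $Z$ is then $O(\N)$ in $H^4$ on $|\xi|\le2/h$. Also $|D-D^0|\le h^2\xi^4$. Freeze $p$ on an interval of length $\tau'=h^{-8/5}$. There, $\tilde Z=\mathbf 1_{|\xi|\le1/h}Z$ satisfies
\[
i\partial_y\tilde Z=\alpha L^0\tilde Z+O(h^2\N),\qquad\la\tilde Z,e_l^0\ra=O(h^2\N).
\]
The second estimate comes from \eqref{boot} and Proposition \ref{interp}(2). By Duhamel's formula on $\mathcal Y$ and \eqref{gain0}, the quadratic mean of $\|\tilde Z\|_-$ over the interval is $O((\tau'^{-1/4}+h^2\tau')\N)=O(h^{0.4}\N)$. As $S$ is almost constant on such intervals, \eqref{gain} follows from \eqref{step}.

\medskip
\emph{4. The coupling to the radiation.} Define
\[
\mathcal H=\sup_{|j|\ge\xi_1-6}e^{-(|j|-10\pi/h)_+}\|P_jZ\|_{\beta,-},\qquad
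\mathcal L=\sum_{|j|\ge\xi_1-8}\big(\|P_j\V Y\|_{\beta,+}+\|P_j\V\chi\partial_yY\|_{\beta,+}\big).
\]
We claim that
\begin{equation}\label{leak}
\mathcal L\lesssim h^{1/20}\N,\qquad\mathcal H\lesssim h^{0.15}\N .
\end{equation}
Fix $y_*$ and let $\varpi=\exp(-|y-y_*|^{4/5})$. Freeze $p$ at $y_*$; the error, $\tO(\ep^2\delta|y-y_*|)$, is negligible. Put
\[
\mathfrak z(\xi)=(\chi-\chi_2)(\xi)\|\varpi\widehat Z(\cdot,\xi)\|_{L^2},\qquad
\mathfrak a=\|\varpi\chi_2Z\|_{L^2L^2_-}+\ep^{0.4}\|\varpi Z^\circ\|_{L^2L^2}.
\]
To estimate the Fourier transform of $\V\chi_2Z$, move the weight $\la X\ra^2$ onto the coefficients of $\V$ as derivatives in $\xi$. Since $\Psi\gtrsim1$ near the support of $\chi_2$, \eqref{sharp} gives
\begin{equation}\label{low}
|\partial_\xi^l\widehat{\V\chi_2Z}|\lesssim h^{-\theta}\|\chi_2Z\|_-\,\Psi_3 .
\end{equation}
Now take the Fourier transform of \eqref{eqZ2}, and use Bernstein's inequality in $y$, \eqref{low}, \eqref{B2} and Lemma \ref{harnack}. For a constant $C_0$ independent of $K_1$, we get on $\Sigma$
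\[
(D-C_0)\mathfrak z\le\V^\#\mathfrak z+Ch^{-\theta}\mathfrak a\,n+\mathfrak e,\qquad
\|\mathfrak e\|\lesssim\|\varpi(F_1+F_2)\|_{L^2L^2}+\|\varpi\chi\V(1-\chi)Z\|_{L^2L^2}.
\]
Since $D$ is large on $\Sigma$, a Neumann series gives $\mathfrak z_1\ge0$, supported in $\Sigma$, with $(D-C_0)\mathfrak z_1=\V^\#\mathfrak z_1+\mathfrak e$ there and $\|\mathfrak z_1\|\lesssim\|\mathfrak e\|$. Lemma \ref{major}(1), applied to $(\mathfrak z-\mathfrak z_1)_+$, gives
\[
\mathfrak z\le Ch^{-1-2\theta}\mathfrak a\,\Psi+\mathfrak z_1 .
\]
Convolve with the Fourier transforms of the coefficients of $\V$ and with their derivatives. By \eqref{sharp}, \eqref{low} and Lemma \ref{harnack},
\[
\|\varpi P_j\V Y\|_{L^2L^2_+}\lesssim e^{-(|j|-\xi_1)/2}\big(h^{-1-3\theta}S\mathfrak a+\|\mathfrak e\|\big),\qquad|j|\ge\xi_1-8 .
\]
By Bernstein's inequality, the same bound holds for $\chi\partial_yY$. Multiply by $\beta(y_*)$ and take the $L^2$ norm in $y_*$. By \eqref{bins}, $\|\chi\V(1-\chi)Z\|_{\beta,+}\lesssim\mathcal H$. So \eqref{gain} yields
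\[
\mathcal L\lesssim h^{0.1-3\theta}\N+\mathcal H .
\]
On the other hand, \eqref{bin}, \eqref{bins}, \eqref{B2} and \eqref{F2} give
\[
\mathcal H\lesssim h^{1/2}(\mathcal L+\mathcal H)+h^{0.15}\N .
\]
The indices $|j|>30\pi/h$ are negligible here because of the exponential factor in $\mathcal H$. The last two inequalities prove \eqref{leak}.

\medskip
\emph{5. The estimate of $\zeta-\ul Y$.} We have
\begin{equation}\label{commut}
[\chi,\V]Z=\chi\V(1-\chi)Z-(1-\chi)\V Y .
\end{equation}
This has spectrum in $|\xi|\le6\pi/h$, and is $O(\mathcal H+\mathcal L)$ in $\|\cdot\|_{\beta,+}$. The other forcing terms in the equation for $\zeta-\ul Y$ were estimated in parts 1 and 2. Lemma \ref{decay} gives
\begin{equation}\label{fastpart}
\|\zeta-\ul Y\|\lesssim h^{1/20}\N\qquad(y\le y_1-\tau).
\end{equation}

\medskip
\emph{6. The energy of $Y$.} Let $\mathcal E=\frac\alpha2\la(D-\V-\V_1)Y,Y\ra$. From \eqref{eqZ} and \eqref{ell},
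\[
\partial_y\mathcal E=\big\la\alpha[\chi,\V+\V_1]Z-\chi F_2+\chi\K_K\alpha R_1+\chi\K_K\alpha\B(\zeta),\ \partial_yY\big\ra+O(h^{-1/2}\g\N^2).
\]
We integrate from $-\infty$ to some $y\le y_1-\tau$. The last term and the term in $F_2$ contribute $O(h^{0.4}\N^2)$. By \eqref{commut} and the symmetry of $\V$, the commutator with $\V$ contributes $O(\mathcal H\mathcal L)$. The commutator with $\V_1$ involves only frequencies $|j|\le10\pi/h$ and contributes $O(h^{0.7}\N\cdot h^{-1/2}\mathcal H)$. The term in $R_1$ is $\tO(\ep\delta)$ after an integration by parts.

It remains to treat $\int\la\K_K\alpha\B(\zeta),\chi^2\partial_yZ\ra dy$. We have $Z=Z^\flat+\K_K\zeta^\sharp$ and $\chi Z^\flat=Z^\flat$. By \eqref{zs}, \eqref{B1} and \eqref{B2}, replacing $\chi^2$ by $1$ costs $\tO(\ep^{1.24+0.89})$. Write $\alpha\B=\nabla W$ and expand around $Z^\flat$. The terms with two or more factors $\zeta^\sharp$ contribute $\tO(\delta\ep^{1.78})$. The others are
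\[
\int\Big(\la\K_K\ul{\nabla W(Z^\flat)},\partial_yZ^\flat+\partial_y\K_K\zeta^\sharp\ra+\la\K_K(\ul{\nabla^2W(Z^\flat)}\zeta^\sharp),\partial_yZ^\flat\ra\Big)dy .
\]
Products of at most three $K/3$-slow factors are $K$-slow. So Proposition \ref{interp}(3) turns this into
\[
\int\partial_y\Big(\int W(Z^\flat)\,dX+\la\nabla W(Z^\flat),\K_K\zeta^\sharp\ra\Big)dy .
\]
The errors in doing so come from the end point and from the variation of $p$, and are $\tO(\delta^3)$. The last integral is $\tO(\delta^3)$ as well.

Hence $\mathcal E\lesssim h^{1/10}\N^2$. By \eqref{boot} and Proposition \ref{interp}(2), $\la Y,e_l\ra=O(\ep)$. So \eqref{coer} gives $\|Y\|\lesssim h^{1/20}\N$. With \eqref{fastpart}, this completes the proof.
\end{proof}

Since $\zeta(0)=0$, induction over the steps gives
\begin{equation}\label{final}
\sup_{[0,T]}\|\zeta\|\le\exp(Ch^{-0.9}|\log h|)\,\ep^{0.9993}\le\delta/2 .
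\end{equation}

\subsection{Control of the parameters}
We now improve the other bounds in \eqref{boot}. By \eqref{eqz}, with products taken on the grid,
\begin{equation}\label{mom}
\frac d{dt}\la\zeta,e_l\ra=\la\zeta,(D-\V-\V_1)ie_l\ra-\la B_\varphi(\zeta),ie_l\ra-\la R_1,ie_l\ra+\tO(\delta^3).
\end{equation}
Differentiating $D\varphi=N(\varphi)-f$ in $p$ gives $(D-\V)ie_{l+2}=e_l+\tS(\ep)$ for $l=1,2$. Hence
\[
\dot{\mathbf b}=\mathbf a+\tO(\delta^2).
\]
We claim that
\begin{equation}\label{adot}
\dot{\mathbf a}=-\mathbf g+\dot{\mathbf q}+\mathbf n,\qquad|\mathbf q|\lessapprox\delta^2,\qquad\|\mathbf n\|_{L^2}\lessapprox\delta^3/\ep .
\end{equation}
To prove this, we examine the three main terms of \eqref{mom} for $l=1,2$.
\begin{itemize}
\item The function $d_l=(D-\V-\V_1)ie_l$ equals $-if-\V_1i\varphi$ or $f'+\V_1\varphi'$. Its spectrum lies in $|\xi|\le8\pi/h$, and $\|P_jd_l\|_+\lessapprox\ep e^{-a||j|-\xi_1|}$. On each step, $\la\zeta,d_l\ra-\kappa_1*\la\zeta,d_l\ra$ is the derivative of a quantity $\tO(\ep\delta)$. Moreover $\kappa_1*\la\zeta,d_l\ra=\la\K_1\zeta,d_l\ra+\tO(\ep^3\delta)$, which has $L^2$ norm $\tO(\delta^2)$ by Lemma \ref{crude}. The truncations at the ends of the steps cost $\tO(\ep\delta)$ in $L^2$.
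\item The quadratic terms are derivatives. Up to $\tO(\delta^3)$, \eqref{eqz} gives
\begin{align*}
\la B_\varphi(\zeta),i\varphi\ra&=\la i\V\zeta,\zeta\ra=\tfrac12\tfrac d{dt}\|\zeta\|^2,\\
\la B_\varphi(\zeta),\varphi'\ra&=\tfrac12\la\V'\zeta,\zeta\ra=\tfrac d{dt}\big[\tfrac1{2v}\la(\Omega+\omega-\V)\zeta,\zeta\ra\big].
\end{align*}
\item On $\R$ we have $\la R_1,ie_l\ra=\mathbf g_l+\tO(\ep^3)$, by Proposition \ref{profile} and \eqref{feedback}. By Poisson summation, the product on the grid differs from this by $\tO(\ep^3)$ and by a function of $(p,y)$. That function is $\tO(\ep^2)$, has $p$-derivative $\tO(\ep)$, and is $h$-periodic in $y$ with mean zero. So it is the time derivative of a quantity $\tO(\ep^2)$, up to $\tO(\ep^3)$.
\end{itemize}

This proves \eqref{adot}. The vector $\mathbf y=(\sigma\mathbf b,\mathbf a-\mathbf q,\mathbf g/\sigma)$ therefore solves
\[
\dot{\mathbf y}=\sigma\mathbf A\mathbf y+(0,\mathbf n,0)+\tO(\sigma\delta^2),\qquad\mathbf y(0)=\tO(\delta^2),
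\]
where $\mathbf A$ is a constant matrix whose only eigenvalue is $-1$. It follows that
\[
|\mathbf y|\lessapprox\delta^2+\sigma^{-1/2}\delta^3/\ep\le\ep^{1.69},\qquad
\|\mathbf y\|_{L^2}\lessapprox\delta^2/\ep+\sigma^{-1}\delta^3/\ep\le\ep^{0.99}.
\]
Consequently
\[
|\mathbf a|+|\mathbf b|\lessapprox\ep^{1.09},\quad|\mathbf g|\lessapprox\ep^{2.29},\quad\|\mathbf g\|_{L^2}\lessapprox\ep^{1.59},\quad\|\dot{\mathbf g}\|_{L^1}\lessapprox\ep^{1.19}.
\]

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{final} and the last estimates, all the inequalities in \eqref{boot} are strict. Hence $v(T)=v_1$. By \eqref{law}, $v$ decreases strictly and $T=\ep^{-2+o(1)}$. Since $m=1+O(h)$, Lemma \ref{core} and Proposition \ref{profile} give $\phi=Q_v+O(h)$ in every $H^s(\hZ)$. The functions $\zeta$ and $r(0)$ are exponentially small. On the grid, the spectrum of $r$ is that of the cutoffs $\Pi_\iota$ reduced modulo $2\pi/h$.

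The energy of $Q_v$ is $v^2-4/3+O(h)$. Also $\|r\|_\infty\lessapprox\ep$, so the interaction between $r$ and the soliton and the quartic energy of $r$ are exponentially small. Conservation of energy gives $\|r(t)\|_{\dot H^1}^2=v_0^2-v(t)^2+O(h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $\lambda>0$, and let $u$ be given by Theorem \ref{thm2} on the grid of mesh $\lambda h$. Then $\lambda u(\lambda^2t,\lambda x)$ solves \eqref{dnls} on $\hZ$. As $h\to0$, the squared $H^s$ norm of its soliton part tends to
\[
\mathsf n(\lambda,v)=\pi\lambda\int\la\lambda\xi\ra^{2s}\sech^2\big(\tfrac\pi2(\xi-\tfrac v2)\big)d\xi .
\]
The $H^s$ norm of its radiation is $o(1)$ initially, and is comparable to $h^{(1-s)/2}$ at the final time. Take $v_1=1$.

If $s>1$, take $v_0=2$, and $\lambda$ so small that $\mathsf n(\lambda,2)<\eta^2$. The radiation gives the lower bound.

If $0<s<1$, the radiation is negligible. Take $\lambda$ so small that $\mathsf n(\lambda,1)<\eta^2$, then $v_0$ so large that $\mathsf n(\lambda,v_0)>\eta^{-2}$. Reverse time, using the symmetry $u(t)\mapsto\bar u(T-t)$.

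If $-1/2<s<0$, the radiation is again negligible. For large $\lambda$ we have $\mathsf n(\lambda,1)\gtrsim\lambda^{1+2s}$. Take $\lambda$ so large that $\mathsf n(\lambda,1)>\eta^{-2}$, then $v_0$ so large that $\mathsf n(\lambda,v_0)<\eta^2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} J. Bernier, Bounds on the growth of high discrete Sobolev norms for the cubic discrete nonlinear Schr\"odinger equations on $h\mathbb Z$, \emph{Discrete Contin. Dyn. Syst.} 39 (2019); arXiv:1805.02468.
\bibitem{BF} J. Bernier and E. Faou, Existence and stability of traveling waves for discrete nonlinear Schr\"odinger equations over long times, \emph{SIAM J. Math. Anal.} 51 (2019); arXiv:1805.03578.
\bibitem{Bo} J. Bourgain, On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE, \emph{Int. Math. Res. Not.} (1996).
\bibitem{C} Q. Chauleur, Growth of Sobolev norms and strong convergence for the discrete nonlinear Schr\"odinger equation, arXiv:2306.15274.
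\bibitem{GS} V. Gelfreich and D. Sauzin, Borel summation and splitting of separatrices for the H\'enon map, \emph{Ann. Inst. Fourier} 51 (2001).
\bibitem{HN} N. Hayashi and P. I. Naumkin, Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations, \emph{Amer. J. Math.} 120 (1998).
\bibitem{JW} M. Jenkinson and M. I. Weinstein, Onsite and offsite bound states of the discrete nonlinear Schr\"odinger equation and the Peierls--Nabarro barrier, \emph{Nonlinearity} 29 (2016).
\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966).
\bibitem{Kp} D. J. Kaup, Closure of the squared Zakharov--Shabat eigenstates, \emph{J. Math. Anal. Appl.} 54 (1976); Perturbation theory for solitons in optical fibers, \emph{Phys. Rev. A} 42 (1990).
\bibitem{KVZ} R. Killip, M. Vi\c san and X. Zhang, Low regularity conservation laws for integrable PDE, \emph{Geom. Funct. Anal.} 28 (2018).
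\bibitem{KT} H. Koch and D. Tataru, Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension, \emph{Duke Math. J.} 167 (2018).
\bibitem{OB} O. F. Oxtoby and I. V. Barashenkov, Moving solitons in the discrete nonlinear Schr\"odinger equation, \emph{Phys. Rev. E} 76 (2007).
\bibitem{SK} H. Segur and M. D. Kruskal, Nonexistence of small-amplitude breather solutions in $\phi^4$ theory, \emph{Phys. Rev. Lett.} 58 (1987).
\bibitem{SW} A. Soffer and M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, \emph{Invent. Math.} 136 (1999).
\bibitem{So} V. Sohinger, Bounds on the growth of high Sobolev norms of solutions to nonlinear Schr\"odinger equations on $\mathbb R$, \emph{Indiana Univ. Math. J.} 60 (2011).
\bibitem{St} G. Staffilani, On the growth of high Sobolev norms of solutions for KdV and Schr\"odinger equations, \emph{Duke Math. J.} 86 (1997).
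\bibitem{StK} A. Stefanov and P. G. Kevrekidis, Asymptotic behaviour of small solutions for the discrete nonlinear Schr\"odinger and Klein--Gordon equations, \emph{Nonlinearity} 18 (2005).
\bibitem{We} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, \emph{SIAM J. Math. Anal.} 16 (1985).
\bibitem{Wr} J. D. Wright, A simple model of radiating solitary waves, arXiv:2202.06339.
\end{thebibliography}

\end{document}
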